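# Singularizing the first inaccessible takes a Woodin cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a covering theorem for the core model $K$. If there is no inner model with a Woodin cardinal, $\alpha$ is a singular cardinal, and $C\subseteq\alpha$ is a club of singular cardinals, then $\alpha$ is singular in $K[C]$. It follows that a precipitous ideal on the first inaccessible is equiconsistent with a Woodin cardinal, which answers a 1994 question of Gitik. Singularizing the first inaccessible by forcing has the same strength. We also show in ZF that if the first inaccessible is measurable, then Projective Determinacy holds and there are inner models with any finite number of Woodin cardinals. The previous lower bound, due to Gitik, Hayut and Karagila, was $o(\kappa)\ge\kappa+1$.

## 1. Introduction

How much can an inaccessible cardinal resemble a measurable if it is not Mahlo? We consider three forms of this question.

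**Measurability without choice.** In ZF, an uncountable cardinal $\kappa$ is *inaccessible* if no set in $V_\kappa$ maps cofinally into $\kappa$. Starting from one measurable, Hayut and Karagila [HK] made the least Mahlo cardinal the least measurable. Starting from a $\kappa^{++}$-supercompact, Gitik, Hayut and Karagila [GHK] made the least inaccessible the least measurable. They proved the lower bound $o(\kappa)\ge\kappa+1$, and asked whether it can be improved and what the exact strength is. Apter [Ap] had obtained the analogous model for the least weakly inaccessible from AD. Mohammadpour, Rajala and Thei [MRT] recently extended his construction. They expect that the configuration of [GHK] can be obtained from less than a Woodin limit of Woodin cardinals.

**Precipitous ideals.** Gitik [Gi, Question 4] asked how strong the statement "there is a precipitous ideal over the first inaccessible" is. He noted that a Woodin cardinal suffices, by work of Shelah and Woodin, and that $o(\kappa)=\kappa$ is needed.

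**Changing cofinality.** Singularizing a non-Mahlo inaccessible while keeping it a strong limit requires $o(\kappa)\ge\kappa$ [GHK]. Benhamou, Gitik and Hayut [BGH] obtained $o(\kappa)\ge\kappa^++1$ in the case where a tree Prikry forcing absorbs the forcing that shoots a club through the singulars.

All these lower bounds are below $o(\kappa)=\kappa^{++}$. For the core model below a Woodin cardinal, weak covering is known [MSS, MS1, JS]. It is also known that a singular cardinal which is regular in $K$ is measurable in $K$ [MS2]; see [SZh] for recent refinements. We add the following theorem. "Club" means closed and unbounded, also at cofinality $\omega$.

**Theorem A.** *Assume there is no inner model with a Woodin cardinal.*

1. *If $\alpha$ is a singular cardinal and $C\subseteq\alpha$ is a club of singular cardinals, then $\alpha$ is singular in $L[A,C]$ for some $A\in\mathcal P(\alpha)\cap K$.*
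2. *If a set forcing turns a regular cardinal $\alpha$ into a singular cardinal, then $\alpha$ is weakly Mahlo.*

This determines the exact strength in the second and third problems.

**Theorem B.** *The following are equiconsistent over ZFC.*

1. *There is a Woodin cardinal.*
2. *The first inaccessible carries a precipitous ideal.*
3. *Some weakly inaccessible cardinal that is not weakly Mahlo carries a precipitous ideal.*
4. *Some set forcing gives the first inaccessible cofinality $\omega$ without adding bounded subsets to it.*
5. *Some set forcing turns a regular cardinal that is not weakly Mahlo into a singular cardinal.*

For the first problem we obtain the following.

**Theorem C (ZF).** *Let $\kappa$ be measurable.*

1. *If some club in $\kappa$ consists of singular cardinals, then there is an inner model with a Woodin cardinal. This applies when $\kappa$ is the least weakly inaccessible.*
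2. *If $\kappa$ is inaccessible and not Mahlo, then for every $n$ there is an inner model with $n$ Woodin cardinals, and Projective Determinacy holds.*

We do not determine the exact strength of the hypotheses of Theorem C.

The main step is Theorem 4.1. Roughly, it says that when an inaccessible of an extender model is singularized and its successor is preserved, its canonical functions remain unbounded. This holds for all extender models below a superstrong cardinal.

Several ideas come from earlier work. The two cases of Lemma 3.1 are modelled on the mouse and protomouse cases in Schimmerling and Zeman's construction of square sequences [SZ], which extends Jensen's. Step 1 of Theorem 4.1 is a form of the pseudo-Prikry theorem of Gitik [Gi] and Džamonja–Shelah [DS]. The use of Vopěnka's theorem in Section 7 follows [HK, GHK].

## 2. Conventions and quoted results

We work in ZFC until Section 7.

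### Fine structure

We use premice with Jensen's $\lambda$-indexing, as in [Ze, Chapter 9] and [SZ]. A *mouse* is a countably iterable premouse. We write $N|\gamma$ for the initial segment of $N$ of height $\gamma$, $\rho_k(N)$ for the projecta, and $N^k$ for the $k$-th standard reduct, with $N^0=N$. The $\Sigma_1$ Skolem hull of $X$ in a reduct $R$ is $\operatorname{Hull}^R(X)$. Finite sets of ordinals are listed in decreasing order.

If $N$ is active with top extender $F$ and critical point $\mu$, then $N$ without its top extender is $\operatorname{Ult}(N|\mu^{+N},F)$. The ultrapower map $i_F$ is cofinal, and $i_F(\mu)$ is the largest cardinal of $N$.

Throughout, $W$ is an **extender model below a superstrong**. This means a set or class mouse satisfying ZFC such that neither it nor any initial segment satisfying ZFC has a superstrong cardinal. Its extender sequence is $E^W$. We use the restriction as follows.

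> $(\dagger)$ Suppose $F$ is on the sequence of $W$ with critical point $\mu$, and $\beta$ is a cardinal of $W$ with $\mu<\beta\le i_F(\mu)$. Then $i_F(h)(a)\ge\beta$ for some $h:\mu^n\to\mu$ in $W$ and some $a\in\beta^n$. In particular, $\beta<i_F(\mu)$.

Otherwise $F{\restriction}\beta$ would witness that $\mu$ is superstrong in $W$.

The next three facts are standard; see [Ze, Chapters 1, 3 and 9] and [SZ]. In Facts 2.1 and 2.2, $N$ is a proper initial segment of $W$ with
$$\rho_\omega(N)=\rho_{k+1}(N)=\beta<\rho_k(N),$$
and $p=(p_0,\dots,p_{l-1})$ is the part of its standard parameter below $\rho_k(N)$.

**Fact 2.1 (soundness and solidity).** We have $N^k=\operatorname{Hull}^{N^k}(\beta\cup p)$. For each $m<l$, the $\Sigma_1$ theory of $N^k$ with parameters in $p_m\cup\{p_0,\dots,p_{m-1}\}$ belongs to $N$.

The latter property is equivalent to the existence of generalized solidity witnesses, and being such a witness is $\Pi_1$. So the property passes forward along $\Sigma_1$-preserving maps of reducts. It passes backward along $\Sigma_0$-preserving maps that have $p$ and the witnesses in their range.

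**Fact 2.2 (ultrapowers and interpolation).**

(i) Let $G$ be an extender over $N$ with critical point $\beta$. The fine ultrapower $H$ of $N$ by $G$, if well-founded, is a premouse of the same type as $N$. Its reduct $H^k$ is the $\Sigma_0$ ultrapower of $N^k$, and the map $N^k\to H^k$ is cofinal and $\Sigma_1$-preserving.

(ii) Exclude the case where $k=0$ and $N$ is active with critical point below $\beta$. Let $Y\prec N$ contain $\beta$ and the standard parameter, and put
$$X=\{h(\xi):\xi<\beta,\ h\in Y\cap N^k\text{ a function with domain }\beta\}.$$
Then $X\prec_{\Sigma_0}N^k$, and the transitive collapse of $X$ is $H^k$ for a premouse $H$ of the same type as $N$. The inverse of the collapse extends to a cardinal preserving, $\Sigma_0^{(k)}$-preserving map $H\to N$.

**Fact 2.3 (condensation).** Let $N$ be a sound mouse and $H$ a premouse of the same type. Let $\pi:H\to N$ be cardinal preserving and $\Sigma_0^{(k)}$-preserving, with $\pi{\restriction}\beta=\mathrm{id}$, where $\beta=\rho_{k+1}(H)$. Then $H$ is solid and its standard parameter is universal. If moreover $H$ is sound, $H\ne N$, and $\beta$ is a cardinal of $N$, then $H$ is a proper initial segment of $N$.

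This is a special case of [Ze, Theorem 9.3.2], whose three other alternatives are excluded as follows. Since $N$ is sound, $H$ is not a core of $N$. Since $H$ is sound, it is not an ultrapower taken at or above the projectum. In the remaining alternative, $\nu=\operatorname{crit}(\pi)$ indexes an extender and $H$ is a proper segment of the ultrapower by that extender. There $\nu$ is a cardinal, so $\nu=\beta$. But a cardinal of $N$ indexes no extender.

These facts and Sections 3–5 apply equally to premice over a set of ordinals $x$, at cardinals above $\sup x$.

### Exact upper bounds

**Fact 2.4 (Shelah; see [AM, Theorem 2.15]).** Let $\mathcal U$ be an ultrafilter on an infinite cardinal $\delta$, and let $\lambda>\delta^+$ be regular. Let $\langle h_\xi:\xi<\lambda\rangle$ be a $<_{\mathcal U}$-increasing sequence of ordinal functions on $\delta$. Suppose every unbounded subset of $\lambda$ has a subset of order type $\delta^+$ along which the sequence is pointwise increasing on a single set in $\mathcal U$.

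Then the sequence has an upper bound $h$ with $\operatorname{cf}(h(i))>\delta$ for all $i$ that is *exact*: every function $<_{\mathcal U}h$ is $<_{\mathcal U}h_\xi$ for some $\xi$.

### Core models

We use the $\lambda$-indexed presentations of core models. See [Fu] for the translation from Mitchell–Steel indexing.

**Fact 2.5 ([JS, Theorem 1.1]).** Assume there is no inner model with a Woodin cardinal. Then $K$ exists, is iterable, and is unchanged by set forcing. In $V$ and in every set-generic extension, $\beta^{+K}=\beta^+$ for all singular cardinals $\beta$.

The next fact is the usual relativized form of the theory of [St2, MSS, MS1]. See [St3], and [GSS, BS] for its use in inductions on $n$. We need it only for Theorem C(2). Here $M_0^\#(x)=x^\#$.

**Fact 2.6.** Let $\kappa$ be measurable, and suppose a $\kappa$-iterable $M_n^\#(y)$ exists for every bounded $y\subseteq\kappa$. Let $x\subseteq\kappa$ be bounded, and suppose there is no $\kappa$-iterable $M_{n+1}^\#(x)$.

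Then the core model $K(x)$ of height $\kappa$ exists. It is iterable, $(n+1)$-small, and unchanged by forcing of size less than $\kappa$. In $V$ and in every such extension, it computes $\beta^+$ correctly for all singular cardinals $\beta\in(\sup x,\kappa)$.

The models in Facts 2.5 and 2.6 are below a superstrong.

## 3. A dichotomy for collapsing structures

Let $\beta$ be an uncountable limit cardinal of $W$. Let $S_\beta$ be the closure in $\beta^{+W}$ of the set of $\tau\in(\beta,\beta^{+W})$ such that
$$W|\tau\models \mathrm{ZF}^-+\text{“$\beta$ is the largest cardinal”}.$$
By $(\dagger)$, no $\tau\in S_\beta$ indexes an extender.

For $\tau\in S_\beta$, let $N_\tau$ be the first initial segment of $W$ of height at least $\tau$ that projects to $\beta$. Then $\tau=\beta^{+N_\tau}$, where this means the height if $\beta$ is the largest cardinal. Define $k(\tau)$ by
$$\rho_{k(\tau)+1}(N_\tau)=\beta<\rho_{k(\tau)}(N_\tau).$$
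Let $R_\tau$ be the $k(\tau)$-th reduct of $N_\tau$, and let $p_\tau$ be the part of the standard parameter lying in $R_\tau$.

For $m\le|p_\tau|$ and $\gamma\le\beta$, put
$$T_\tau(m,\gamma)=\{(\varphi,a):\varphi\text{ is }\Sigma_1,\ a\in\gamma^{<\omega},\ R_\tau\models\varphi(a,p_\tau{\restriction}m)\}.$$
Here $p_\tau{\restriction}m$ lists the $m$ largest elements of $p_\tau$, which are named in $\varphi$ by constants. Write $T_\tau=T_\tau(|p_\tau|,\beta)$. These theories have two basic properties.

* **(T1)** The map $\tau\mapsto T_\tau$ is injective on $S_\beta$. Indeed, by soundness $T_\tau$ determines $R_\tau$, and hence $\tau$.
* **(T2)** If $m<|p_\tau|$ or $\gamma<\beta$, then $T_\tau(m,\gamma)\in W|\tau$. The first case is solidity. The second holds because bounded subsets of $\beta$ in $W$ lie in $W|\beta$.

**Lemma 3.1.** *Let $\sigma<\beta^{+W}$ be a limit point of $S_\beta$ of uncountable cofinality. There is a club $E\subseteq S_\beta\cap\sigma$ for which one of the following holds.*

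**(a)** *$T_\tau\subseteq T_{\tau'}$ whenever $\tau<\tau'$ are in $E$.*

**(b)** *There are $\mu<\beta$ and numbers $m(\tau)\le|p_\tau|$, for $\tau\in E$, such that $\tau\mapsto T_\tau(m(\tau),\mu)$ is injective on $E$ and*
$$\beta\notin\operatorname{Hull}^{R_\tau}\bigl(\mu\cup p_\tau{\restriction}m(\tau)\bigr)\qquad\text{for all }\tau\in E.$$

**Proof.** Write $N=N_\sigma$, $R=R_\sigma$ and $p=p_\sigma$.

**Case 1: $k(\sigma)>0$, or $N$ is passive, or its top extender has critical point at least $\beta$.**

Put $k=k(\sigma)$. Take a continuous increasing chain of length $\operatorname{cf}\sigma$ of structures $Y\prec N$, each of size less than $\operatorname{cf}\sigma$, whose union is cofinal in $\sigma$. Let each contain $\beta$, the standard parameter and its solidity witnesses. Let $E$ consist of the ordinals $\sup(Y\cap\sigma)$ that lie in $S_\beta$.

Fix $\tau=\sup(Y\cap\sigma)\in E$, and form $X$ and $H$ as in Fact 2.2(ii). Since $\sigma=\beta^{+N}$, we have $X\cap\sigma=\tau$. Thus $\beta^{+H}=\tau$.

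Let $\gamma=\sup(Y\cap\rho_k(N))$, and let $R|\gamma$ be $R$ with its universe and predicates cut off at $\gamma$. The set $X$ is $\Sigma_0$-elementary and cofinal in $R|\gamma$, so it is $\Sigma_1$-elementary there. Every element of $Y\cap R$ is $\Sigma_1$-definable from parameters in $\beta\cup p$, with a witness in $Y\cap R$. Therefore
$$X=\operatorname{Hull}^{R|\gamma}(\beta\cup p).$$

It follows that $H\in W$ and $\rho_{k+1}(H)\le\beta$. Since $\beta$ is a cardinal of $W$ and $W|\beta\subseteq H$, we get $\rho_\omega(H)=\rho_{k+1}(H)=\beta$. The preimage of $p$ generates $H^k$ over $\beta$ and is solid by Fact 2.1. So it is the standard parameter of $H^k$, and $H$ is sound. By condensation, $H$ is an initial segment of $W$. Hence $H=N_\tau$.

Thus $T_\tau$ is the $\Sigma_1$ theory of $R|\gamma$ with parameters in $\beta\cup p$. These theories increase with $\gamma$, so (a) holds.

**Case 2: $k(\sigma)=0$ and $N$ has a top extender $F$ with critical point $\mu<\beta$.**

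Let $\mu^+$ denote $\mu^{+W}$. Let $i:W|\mu^+\to U$ be the ultrapower map of $F$, so that $N=(U,F)$. This map is fully elementary because $W|\mu^+\models\mathrm{ZFC}^-$. By $(\dagger)$, fix $h_0:\mu^n\to\mu$ and $a_0\in\beta^n$ with
$$\beta\le i(h_0)(a_0)<i(\mu).$$

*The club.* Choose a finite $s\subseteq i(\mu)$ with $\beta\in s$ such that each element of $p$ has the form $i(h)(s)$. For $\theta\le\mu^+$, put
$$Z_\theta=\{i(h)(a,s):h\in W|\theta,\ a\in\beta^{<\omega}\}.$$
If $W|\theta\preceq W|\mu^+$, then $Z_\theta\preceq U$ by Łoś's theorem.

We claim that $Z_{\mu^+}=U$. Let $\mu<\theta<\mu^+$, and let $e\in W$ enumerate $\mathcal P(\mu)\cap W|\theta$ in length $\mu$. Then
$$F\cap i(W|\theta)=\{(i(e)(\xi)\cap\mu,\ i(e)(\xi)):\xi<\mu\}\in Z_{\mu^+}.$$
So $N$ is the union of a chain of transitive substructures that are elements of $Z_{\mu^+}$. It follows that $Z_{\mu^+}$ is $\Sigma_1$-elementary in $N$. It contains $\beta\cup p$, so the claim follows from the soundness of $N$.

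Let $D$ be the club of $\theta<\mu^+$ with $h_0\in W|\theta\prec W|\mu^+$. For $\theta\in D$, the set $\tau(\theta)=Z_\theta\cap\sigma$ is an ordinal, because $\beta+1\subseteq Z_\theta$ and $\sigma=\beta^{+U}$.

If $e\in W$ maps $\mu$ onto $W|\theta$, then every element of $Z_\theta$ has the form $i(e)(\xi)(a,s)$ with $\xi<\mu$. So $Z_\theta$ is covered by a set of size $\beta$ in $U$, and $\tau(\theta)<\sigma$. The map $\theta\mapsto\tau(\theta)$ is nondecreasing, continuous and cofinal in $\sigma$. Let $E$ be its range intersected with $S_\beta$.

For each $\tau\in E$ choose $\theta\in D$ with $\tau=\tau(\theta)$. Note that $\theta\in S_\mu$. Put $m=m(\tau)=|p_\theta|$. We shall prove that $m\le|p_\tau|$ and
$$T_\tau(m,\mu)=T_\theta,\qquad \beta\notin\operatorname{Hull}^{R_\tau}(\mu\cup p_\tau{\restriction}m).\tag{1}$$
Together with (T1) for $S_\mu$, this gives (b).

*An ultrapower of $N_\theta$.* Put $k=k(\theta)$. Composing $i{\restriction}(W|\theta)$ with the collapse of $Z_\theta$ gives an extender over $N_\theta$ with critical point $\mu$. Let $u:N_\theta\to H$ be the fine ultrapower by this extender.

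By Łoś's theorem there is a factor map $\pi:H\to i(N_\theta)$ with $\pi\circ u=i{\restriction}N_\theta$. It is $\Sigma_0^{(k)}$-preserving and, by acceptability, cardinal preserving. Below $u(\mu)$ it inverts the collapse of $Z_\theta$. Hence $H$ is well-founded, $\pi{\restriction}\tau=\mathrm{id}$, and $\beta^{+H}=\tau$. Note that $H\in W$ and that $i(N_\theta)$ is an initial segment of $W$.

Put $q=u(p_\theta)$ and $\bar s=\pi^{-1}(s)$. Every element of $H^k$ has the form $u(h)(a,\bar s)$ with $h\in R_\theta$ and $a\in\beta^{<\omega}$. By the soundness of $N_\theta$,
$$u[R_\theta]=\operatorname{Hull}^{H^k}(\mu\cup q),\qquad H^k=\operatorname{Hull}^{H^k}(\beta\cup\bar s\cup q).\tag{2}$$
As in Case 1, it follows that $\rho_\omega(H)=\rho_{k+1}(H)=\beta$.

*The standard parameter of $H$.* Let $r$ be the part of the standard parameter of $H$ below $\rho_k(H)$. It is the lexicographically least finite set such that the $\Sigma_1$ theory of $H^k$ with parameters in $\beta\cup r$ is not in $H$. By (2), $r\le_{\rm lex}q\cup\bar s$. Every element of $q$ is at least $u(\mu)$, and $u(\mu)>\max\bar s\ge\beta$.

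If $r$ did not begin with $q$, then $r\subseteq q_j\cup\{q_0,\dots,q_{j-1}\}$ for some $j<m$. By Fact 2.1, applied to $u$, the theory of $\beta\cup r$ would then belong to $H$. So $r{\restriction}m=q$.

*The core of $H$.* By Fact 2.3, $H$ is solid and its standard parameter is universal. Let $c:H'\to H$ be the core map. Then $H'$ is sound, $\rho_{k+1}(H')=\beta$, and $H'$ has the same subsets of $\beta$ as $H$. In particular,
$$\beta^{+H'}=\tau<\sigma=\beta^{+i(N_\theta)}.$$
Condensation applied to $\pi\circ c$ shows that $H'$ is an initial segment of $W$. Hence $H'=N_\tau$. Moreover, $c:R_\tau\to H^k$ is $\Sigma_1$-preserving, fixes $\beta$ pointwise, and sends $p_\tau$ to $r$.

By (2), $c$ maps $\operatorname{Hull}^{R_\tau}(\mu\cup p_\tau{\restriction}m)$ onto $u[R_\theta]$. Since $c$ and $u$ are $\Sigma_1$-preserving on reducts, the first half of (1) follows.

The range of $c$ contains $u(h_0)$ and $a_0$. So it contains $u(h_0)(a_0)$, which lies in $[\beta,u(\mu))$. Therefore $\beta\le c(\beta)<u(\mu)$. The range of $u$ misses $[\mu,u(\mu))$, so $c(\beta)\notin u[R_\theta]$. This is the second half of (1). ∎

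## 4. The canonical functions are unbounded

In this section we assume the following.

* $\alpha$ is a singular cardinal, and $\lambda=\alpha^+=\alpha^{+W}$.
* $M$ is an inner model of ZFC with $W|\lambda\in M$.
* In $M$, $\alpha$ is regular and $2^\alpha=\lambda$.

For $\alpha\le\eta<\lambda$, let $e_\eta:\alpha\to\eta$ be the $W$-least bijection. The $\eta$-th canonical function is $f_\eta(\beta)=\operatorname{otp}(e_\eta[\beta])$.

**Theorem 4.1.** *For every $t\in\prod_{\beta<\alpha}\beta^{+W}$, not necessarily in $M$, there is $\eta<\lambda$ such that $\{\beta<\alpha:t(\beta)<f_\eta(\beta)\}$ meets every club of $\alpha$ that belongs to $M$.*

We first record how the objects of Section 3 reflect. Let $\Lambda\subseteq S_\alpha$ be the club of $\eta<\lambda$ with $W|\eta\prec W|\lambda$. Fix a large regular $\Theta$.

Suppose $b\in M$, $b\subseteq H_\Theta^M$ and $|b|^M<\alpha$. Since $\alpha$ is regular in $M$, there is a club in $M$ of ordinals $\beta<\alpha$ of the form $X\cap\alpha$, where $b\cup\{W|\lambda\}\subseteq X\prec H_\Theta^M$. Each such $\beta$ is a limit cardinal of $W$. If $c$ is the transitive collapse of $X$, then $c(\alpha)=\beta$, and the following hold.

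**(R1)** For $\eta\in X\cap[\alpha,\lambda)$ we have $X\cap\eta=e_\eta[\beta]$, so $c(\eta)=f_\eta(\beta)$. In particular, $\eta\mapsto f_\eta(\beta)$ is strictly increasing on $X\cap[\alpha,\lambda)$.

**(R2)** Let $\eta\in X\cap\Lambda$ and $\tau=f_\eta(\beta)$. By condensation, $c(N_\eta)$ is an initial segment of $W$. So $\tau\in S_\beta$, $N_\tau=c(N_\eta)$ and $p_\tau=c(p_\eta)$. Consequently
$$T_\tau(m,\gamma)=T_\eta(m,\gamma)\qquad\text{for all }m\le|p_\eta|\text{ and }\gamma\le\beta.$$
Also, if $\gamma<\beta$ and $\alpha\in\operatorname{Hull}^{R_\eta}(\gamma\cup p_\eta)$, then $\beta\in\operatorname{Hull}^{R_\tau}(\gamma\cup p_\tau)$.

**Proof of Theorem 4.1.** Suppose instead that for each $\eta$ we have $f_\eta\le t$ on a club belonging to $M$.

Let $\delta=\operatorname{cf}\alpha$, and fix an increasing sequence $\langle\gamma_i:i<\delta\rangle$ cofinal in $\alpha$. Fix an ultrafilter $\mathcal U$ on $\delta$ containing all final segments. "Almost all" refers to $\mathcal U$. We use the following observation.

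> $(*)$ Every subset of $\lambda$ of order type $\delta^+$ has a subset of the same order type contained in some $b\in M$ with $|b|^M<\alpha$.

Indeed, the given set is bounded by some $\eta<\lambda$, so it is covered by the $\delta$ sets $e_\eta[\gamma_i]$.

**Step 1. There are $\alpha_i<\alpha$, for $i<\delta$, such that every club in $M$ contains almost all $\alpha_i$.**

In $M$, use diagonal intersections and $2^\alpha=\lambda$ to choose clubs $\langle D_\xi:\xi<\lambda\rangle$ with two properties. Every club contains some $D_\xi$. If $\xi<\eta$, then all sufficiently large elements of $D_\eta$ are limit points of $D_\xi$.

Put $h_\xi(i)=\min(D_\xi\setminus(\gamma_i+1))$. If $b\subseteq\lambda$ belongs to $M$ and $|b|^M<\alpha$, then a single bound below $\alpha$ works for all pairs $\xi<\eta$ from $b$. So $\langle h_\xi(i):\xi\in b\rangle$ is strictly increasing for all large $i$.

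By $(*)$ and Fact 2.4, there is an exact upper bound $\langle\alpha_i:i<\delta\rangle$ with $\operatorname{cf}\alpha_i>\delta$. Exactness gives $\alpha_i\le\alpha$ for almost all $i$, and $\operatorname{cf}\alpha=\delta$. So we may assume that every $\alpha_i$ is below $\alpha$.

Suppose $\alpha_i\notin D_\xi$ for almost all $i$. By exactness there is $\eta>\xi$ with
$$\sup(D_\xi\cap\alpha_i)<h_\eta(i)<\alpha_i$$
for almost all $i$. This is impossible, since $h_\eta(i)\in D_\xi$ for all large $i$.

**Step 2. An exact upper bound for the canonical functions.**

Put $g_\eta(i)=f_\eta(\alpha_i)$. By Step 1, for any $b$ as above, (R1) and (R2) apply at $\beta=\alpha_i$ for almost all $i$. By (R1), $(*)$ and Fact 2.4, the sequence $\langle g_\eta:\alpha\le\eta<\lambda\rangle$ is $<_{\mathcal U}$-increasing and has an exact upper bound $\langle\sigma_i:i<\delta\rangle$ with $\operatorname{cf}\sigma_i>\delta$.

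By our assumption, $i\mapsto t(\alpha_i)$ is also an upper bound. Hence
$$\sigma_i\le t(\alpha_i)<\alpha_i^{+W}$$
for almost all $i$. By (R2) and exactness, $\sigma_i$ is a limit point of $S_{\alpha_i}$ for almost all $i$. So Lemma 3.1 provides clubs $E_i\subseteq\sigma_i$ for almost all $i$.

**Step 3. There is a stationary $\Sigma\subseteq\Lambda$ such that, for each $\eta\in\Sigma$, $g_\eta(i)\in E_i$ for almost all $i$.**

By exactness, for each $\xi\in[\alpha,\lambda)$ there is $\xi'<\lambda$ such that $E_i$ meets $[g_\xi(i),g_{\xi'}(i))$ for almost all $i$. Let $\Sigma$ be the set of $\eta\in\Lambda$ of cofinality $\delta^+$ that are closed under $\xi\mapsto\xi'$.

Fix $\eta\in\Sigma$. Since $\operatorname{cf}\eta\ne\operatorname{cf}\alpha$, we have $\operatorname{cf}^M\eta<\alpha$. Choose a cofinal $b\subseteq[\alpha,\eta)$ in $M$ with $|b|^M<\alpha$. By (R1), for almost all $i$ the sequence $\langle g_\xi(i):\xi\in b\rangle$ is increasing with supremum $g_\eta(i)$. Also $g_\eta(i)<\sigma_i$ for almost all $i$.

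Suppose $g_\eta(i)\notin E_i$ for almost all $i$. Since $E_i$ is closed, for almost all $i$ there is $\xi_i\in b$ such that $E_i$ misses $[g_{\xi_i}(i),g_\eta(i))$. Choose $\xi\in b$ above all the $\xi_i$. Then $E_i$ misses $[g_\xi(i),g_\eta(i))$ for almost all $i$, contradicting $\xi'<\eta$.

**Step 4. Both alternatives of Lemma 3.1 are impossible.**

Suppose (a) holds for almost all $E_i$, and let $\eta<\eta'$ be in $\Sigma$. By (R2), for almost all $i$ the restriction of $T_\eta$ to parameters below $\alpha_i$ is contained in $T_{\eta'}$. These $\alpha_i$ are cofinal in $\alpha$, so $T_\eta\subseteq T_{\eta'}$. The inclusion is strict by (T1). We obtain a strictly increasing $\alpha^+$-sequence of subsets of a set of size $\alpha$, which is impossible.

Suppose (b) holds for almost all $E_i$, with witnesses $\mu_i<\alpha_i$ and $m_i(\cdot)$. For $\eta\in\Sigma$ we have $m_i(g_\eta(i))\le|p_\eta|$ for almost all $i$. So this number has a constant value $m_\eta$ for almost all $i$. Let $\mu\le\alpha$ be least such that $\mu_i\le\mu$ for almost all $i$, and put
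$$A_\eta=T_\eta(m_\eta,\mu).$$
By (R2), the restriction of $A_\eta$ to parameters below $\mu_i$ is $T_{g_\eta(i)}(m_\eta,\mu_i)$ for almost all $i$. The injectivity in (b) therefore shows that the sets $A_\eta$, for $\eta\in\Sigma$, are pairwise distinct.

We claim that $A_\eta\in W|\eta$. By (T2), it suffices to rule out the case where $\mu=\alpha$ and $m_\eta=|p_\eta|$. By soundness there is $\gamma<\alpha$ with $\alpha\in\operatorname{Hull}^{R_\eta}(\gamma\cup p_\eta)$. If $\mu=\alpha$, then $\gamma<\mu_i$ for almost all $i$. Then (R2) gives
$$\alpha_i\in\operatorname{Hull}^{R_{g_\eta(i)}}(\mu_i\cup p_{g_\eta(i)})$$
for almost all $i$. If also $m_\eta=|p_\eta|$, this contradicts (b). The claim follows.

By Fodor's lemma there is a single $\zeta<\lambda$ with $A_\eta\in W|\zeta$ for $\lambda$ many $\eta\in\Sigma$. But these sets are distinct, and $W|\zeta$ has size at most $\alpha$. This contradiction completes the proof. ∎

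## 5. The covering theorem

Let $C$ be a set of ordinals. Call $\beta$ **$C$-singular** if there are $\tau\le\gamma<\beta^{+W}$ such that $L_\gamma[E^W{\restriction}\tau,\ C\cap\beta]$ contains a cofinal map from a smaller ordinal into $\beta$. This notion is absolute between universes containing $W$ and $C$.

**Proposition 5.1.** *Let $\alpha$ be a singular cardinal with $\alpha^{+W}=\alpha^+$, and let $C\subseteq\alpha$ be club. If every limit point of $C$ below $\alpha$ is $C$-singular, then so is $\alpha$.*

**Proof.** Put $\lambda=\alpha^+$ and $M=L[E^W{\restriction}\lambda,C]$. In $M$, take an elementary substructure of size $\alpha$ of a large level of $M$ that contains $\alpha+1$. Its intersection with $W|\lambda$ is transitive, so it collapses to some $L_\gamma[E^W{\restriction}\tau,C]$ with $\tau\le\gamma<\lambda$. Every subset of $\alpha\times\alpha$ in $M$ therefore lies in such a structure. In particular, $M\models2^\alpha=\lambda$.

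Suppose $\alpha$ is not $C$-singular. Then $\alpha$ is regular in $M$, and Section 4 applies. For each limit point $\beta<\alpha$ of $C$, let $t(\beta)$ be an ordinal $\gamma$ witnessing that $\beta$ is $C$-singular. Put $t(\beta)=0$ elsewhere. Let $\eta$ be given by Theorem 4.1. By (R1), we may increase $\eta$ so that $\eta\in\Lambda$.

There is then an $X\prec H_\Theta^M$ containing $\eta$, $C$ and $W|\lambda$ such that $\beta=X\cap\alpha<\alpha$ and $t(\beta)<f_\eta(\beta)$. By elementarity, $\beta$ is a limit point of $C$.

The transitive collapse of $X$ is a model of $\mathrm{ZF}^-$ in which $\beta$ is regular. It contains $C\cap\beta$, and by (R2) it contains $W|f_\eta(\beta)$. So it contains $L_{t(\beta)}[E^W{\restriction}\tau,C\cap\beta]$ for every $\tau\le t(\beta)$. One of these structures singularizes $\beta$, a contradiction. ∎

**Theorem 5.2.** *Let $W$ be an extender model below a superstrong.*

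1. *Let $\alpha$ be a singular cardinal and $C\subseteq\alpha$ a club of singular cardinals. Suppose $\beta^{+W}=\beta^+$ for all $\beta\in C\cup\{\alpha\}$. Then $\alpha$ is $C$-singular. In particular, it is singular in $L[A,C]$ for some $A\in\mathcal P(\alpha)\cap W$.*
2. *Let $\alpha$ be regular, and suppose $\beta^{+W}=\beta^+$ for all sufficiently large singular cardinals $\beta<\alpha$. Suppose that in some generic extension $V[G]$, $W$ is still a mouse, $\alpha$ is a singular cardinal, and $\alpha^{+W}=\alpha^+$. Then $\alpha$ is weakly Mahlo in $V$.*

**Proof.** (1) Apply Proposition 5.1 inductively to $C\cap\beta$ at the limit points $\beta\le\alpha$ of $C$. For the last sentence, let $A$ code the relevant initial segment of $W$.

(2) The cardinal $\alpha$ is a limit cardinal in $V[G]$, and hence in $V$. If it is not weakly Mahlo, then in $V$ there is a club $C\subseteq\alpha$ of singular cardinals whose successors $W$ computes correctly. By (1) in $V$, every limit point of $C$ below $\alpha$ is $C$-singular. By Proposition 5.1 in $V[G]$, so is $\alpha$. But then $\alpha$ is singular in $V$. ∎

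**Proof of Theorem A.** Apply Theorem 5.2 to $W=K$, using Fact 2.5. ∎

## 6. The equiconsistencies

Ideals on $\kappa$ are understood to be $\kappa$-complete and to contain all singletons. We need a standard consequence of core model theory. The argument goes back to [St2, §7]; see also [CS]. We recall it for completeness.

**Lemma 6.1.** *Assume there is no inner model with a Woodin cardinal. Let $j:V\to N\subseteq V[G]$ be the generic ultrapower by a precipitous ideal on $\kappa$. Then $\mathcal P(\kappa)\cap K^N=\mathcal P(\kappa)\cap K$.*

**Proof.** Let $\Omega$ be the successor of a singular strong limit cardinal whose cofinality is sufficiently far above $2^\kappa$. Then $j(\Omega)=\Omega$, and $j$ fixes all points of cofinality greater than $2^\kappa$ in some club of $\Omega$.

We use the theory of thick sets from [JS, §§4–6]. It provides a soundness witness $P$ of height $\Omega$. This is an iterable stable collapsing weasel in which $\Omega$ is thick, with $P|\kappa^+=K|\kappa^+$, such that every thick hull of $P$ contains $P|\kappa^+$. These properties persist in $V[G]$, where every club of $\Omega$ contains a ground model club.

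By elementarity, $j(P)$ is also a stable collapsing weasel in which $\Omega$ is thick. It is iterable in $N$, and hence in $V[G]$. Indeed, under our hypothesis its iterability is invariant under set forcing, and is a $\Pi^1_2$ statement once it has been made countable.

Both weasels are universal. So their coiteration gives maps $i:P\to Q$ and $k:j(P)\to Q$, with no drops on the main branches. The common fixed points of $i$, $j$ and $k$ form a thick set. Hence $i$ and $k\circ j$ agree on $P|\kappa^+$.

Suppose $\mu=\operatorname{crit}(k)<\kappa$. Then $\operatorname{crit}(i)=\mu$, and $i(A)=k(A)$ for all $A\in\mathcal P(\mu)\cap P$. The first extenders used on the two main branches are then compatible, which is impossible in a coiteration.

So both $k$ and $i$ fix $\kappa$ pointwise, and $P$, $Q$ and $j(P)$ have the same subsets of $\kappa$. Finally, $j(P)$ agrees with $K^N$ below $j(\kappa)$. ∎

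**Proof of Theorem B.** The upper bounds are known. Let $\delta$ be Woodin and let $\kappa$ be the first inaccessible.

The collapse $\operatorname{Col}(\kappa,{<}\delta)$ leaves $\kappa$ the first inaccessible and makes the nonstationary ideal on $\kappa$ precipitous ([Go], building on [FMS]). This gives (2).

For (4), force with Woodin's stationary tower $\mathbb P_{<\delta}$ below $\{\beta<\kappa:\operatorname{cf}\beta=\omega\}$; see [La]. The generic embedding has critical point $\kappa$. Its target is closed under ${<}\delta$-sequences in the extension and satisfies $\operatorname{cf}\kappa=\omega$. So $\kappa$ gets cofinality $\omega$, and no bounded subsets of $\kappa$ are added.

Clearly (2) implies (3), and (4) implies (5). By Theorem A(2), statement (5) implies that there is an inner model with a Woodin cardinal.

Finally, assume (3) holds at $\kappa$ and there is no such inner model. Let $C\subseteq\kappa$ be a club of singular cardinals, and let $j:V\to N$ be a generic ultrapower. Then $j(C)\cap\kappa=C$ and $\kappa\in j(C)$. So in $N$, $\kappa$ is a singular cardinal and $C$ is a club of singular cardinals in $\kappa$.

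By Theorem A(1) in $N$, $\kappa$ is singular in $L[A,C]$ for some $A\in\mathcal P(\kappa)\cap K^N$. By Lemma 6.1, $L[A,C]\subseteq V$. This contradicts the regularity of $\kappa$ in $V$. ∎

We can also improve the bound $o(\kappa)\ge\kappa^++1$ of [BGH]. For inaccessible $\kappa$, let $\mathbb Q$ be the forcing of closed bounded sets of singular cardinals below $\kappa$, ordered by end-extension.

**Corollary 6.2.** *If the filter generated by the dense open subsets of $\mathbb Q$ extends to a $\kappa$-complete ultrafilter, then there is an inner model with a Woodin cardinal.*

**Proof.** Given $p\in\mathbb Q$, the map $q\mapsto p\cup(q\setminus(\max p+1))$ pulls dense open sets below $p$ back to dense open sets. So the dense open filter below each condition also extends. By [BGH, §3], some tree Prikry forcing then adds a $\mathbb Q$-generic club $C$.

In the Prikry extension, $\kappa$ is a singular cardinal and $C$ is a club of singular cardinals. But $\kappa$ is regular in $V[C]$, since $\mathbb Q$ is $\kappa$-distributive. If there were no inner model with a Woodin cardinal, this would contradict Theorem 5.2(1) for $W=K$. ∎

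**Remark 6.3.** Theorem 5.2 needs some restriction on superstrong cardinals; compare [BGH, §5]. Suppose $j:V\to N$ has critical point $\kappa$, $j(\kappa)$ is inaccessible, and $V_{j(\kappa)}\subseteq N$. Then $j(\mathbb Q)$ is $j(\kappa)$-distributive in $V$. So one condition lies in $j(D)$ for every dense open $D\subseteq\mathbb Q$, and the ultrafilter derived from it extends the dense open filter. The resulting Prikry forcing preserves cardinals. If $V$ is itself an extender model $W$, the conclusion of Theorem 5.2(1) fails in that extension.

## 7. Measurable cardinals without choice

**Proof of Theorem C.** Work in ZF.

We first check that the hypothesis of (2) implies that of (1). Let $\kappa$ be inaccessible. For $\beta<\kappa$, let $\vartheta(\beta)$ be the least nonzero ordinal onto which $V_\beta$ cannot be mapped. Then $\vartheta(\beta)<\kappa$, since otherwise the set of prewellorderings of $V_\beta$ would map cofinally into $\kappa$. The uncountable closure points of $\vartheta$ form a club of cardinals, and its regular members are inaccessible. So if $\kappa$ is not Mahlo, it contains a club of singular cardinals.

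In both parts, fix such a club $C$ and a nonprincipal $\kappa$-complete ultrafilter $U$ on $\kappa$. For a real $y$, let $\mathcal H_y=\mathrm{HOD}_{U,C,y}$, where $U$, $C$ and $y$ are used as parameters. This is a model of ZFC that contains $C$ and $y$, and in which $\kappa$ is measurable.

Let $t\subseteq\gamma<\kappa$. By Vopěnka's theorem (see [Je, Theorem 15.46]), $\mathrm{HOD}_{U,C,y,t}$ is a set-generic extension of $\mathcal H_y$. The forcing is a well-ordered copy of a subset of $\mathcal P(\mathcal P(\gamma))$. If $\kappa$ is inaccessible, it therefore has size less than $\kappa$.

Given $\xi<\kappa$, let $\alpha_\xi<\kappa$ be the least limit point of $C$ above $\xi$ that is regular in $\mathcal H_y$. It exists because $\kappa$ is Mahlo in $\mathcal H_y$. By minimality, $\alpha_\xi$ is not weakly Mahlo in $\mathcal H_y$.

Since $\alpha_\xi\in C$, it is a singular cardinal of $V$. Choose a cofinal $t\subseteq\alpha_\xi$ of smaller order type. Then $\alpha_\xi$ is a singular cardinal in $\mathrm{HOD}_{U,C,y,t}$. Theorem A(2), applied in $\mathcal H_y$, now gives an inner model with a Woodin cardinal. This proves (1).

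Now suppose $\kappa$ is inaccessible. We show by induction on $n$ that in $\mathcal H_y$, a $\kappa$-iterable $M_n^\#(x)$ exists for every bounded $x\subseteq\kappa$. For $n=0$ this follows from measurability.

Suppose the statement holds for $n$ and fails for $n+1$ at $x$. Let $W=K(x)$ be given by Fact 2.6 in $\mathcal H_y$, and let $\alpha=\alpha_{\sup x}$. The forcing above that singularizes $\alpha$ has size less than $\kappa$. So Fact 2.6 supplies all the hypotheses of Theorem 5.2(2). Hence $\alpha$ is weakly Mahlo in $\mathcal H_y$, a contradiction. This completes the induction and gives inner models with $n$ Woodin cardinals for every $n$.

Closure under all the operators $M_n^\#$ implies Projective Determinacy, and also projective absoluteness for forcing of size less than $\kappa$ (Martin–Steel and Woodin; see [St1]). So both hold in every $\mathcal H_y$.

For reals $y$ and $z$, the model $\mathcal H_{y\oplus z}$ extends $\mathcal H_y$ by a forcing of size less than $\kappa$. The structures $(\omega,\mathcal P(\omega)\cap\mathcal H_y)$ of second-order arithmetic therefore form a directed elementary system. Its union is $(\omega,\mathcal P(\omega))$. Each instance of Projective Determinacy is a sentence true throughout this system, so it is true in $V$. ∎
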